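\documentclass[reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ww}{\mathsf w}
\newcommand{\vv}{\mathsf v}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title[Runge domains as Fatou components]{Every Runge domain is a Fatou component of a H\'enon map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an entire function of one variable, Fatou components with bounded orbits are simply connected and preperiodic. For polynomial H\'enon maps of $\C^2$ such components can wander, but little is known about their complex structure.

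We determine all the complex structures that occur. A complex surface is biholomorphic to a Fatou component with bounded orbits of a polynomial H\'enon map if and only if it is biholomorphic to a Runge domain in $\C^2$. Every Runge domain is realized by a wandering domain, for any prescribed dissipative Jacobian, and in a degree that depends only on the Jacobian. The same classification holds for transcendental H\'enon maps.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The purpose of this paper is to determine which complex surfaces occur as Fatou components of H\'enon maps. These are the automorphisms of $\C^2$ given by
\begin{equation}\label{henon}
F(z,w)=(f(z)-\delta w,z),
\end{equation}
where $\delta\neq0$ and $f$ is either a polynomial of degree at least $2$ or a transcendental entire function. As in the paper of Arosio, Benini, Forn{\ae}ss and Peters \cite{ABFP}, where the transcendental maps were introduced, the Fatou set is defined by normality of the iterates as maps into $\PP^2$. A Fatou component is \emph{orbitally bounded} if all its points have bounded forward orbits. When $f$ is a polynomial, every Fatou component except the escaping set is orbitally bounded.

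Periodic components are known to be quite rigid. Recurrent ones were classified by Bedford and Smillie \cite{BS} for polynomial maps, and in \cite{ABFP} for all automorphisms with constant Jacobian; see \cite{BT2,Kr} for recent refinements. Lyubich and Peters \cite{LP} treated the non-recurrent ones when $|\delta|<(\deg f)^{-2}$. For a dissipative polynomial H\'enon map, each component covered by these results is biholomorphic to the product of $\C$ with a plane, a disk or an annulus.

Much less is known about wandering components. In one variable they do not exist for polynomials \cite{Su}, and for entire functions they are never orbitally bounded \cite{DPU,PRW,Ye}. Transcendental H\'enon maps can have wandering domains biholomorphic to $\C^2$ \cite{ABFP}, or to a Short $\C^2$ \cite{ABP}. Boc Thaler \cite{BT1} realized the ball, and other bounded domains with polynomially convex closure, as wandering domains of more general transcendental automorphisms. In these examples the orbits are unbounded, and the construction modifies the map infinitely often near infinity. A polynomial map offers only finitely many parameters, and the existence of a wandering domain, left open in \cite{ABFP}, is a theorem of Berger and Biebler \cite{BB}.

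There is one easy restriction. Let us call an open set $\Omega\subset\C^2$ \emph{Runge} if it contains the polynomial hull of each of its compact subsets. Orbitally bounded Fatou components are Runge by the maximum principle. We prove that, up to biholomorphism, there is no other restriction.

\begin{thm}\label{main}
Let $0<|\delta|<1$. There is an integer $d_0$ with the following property. For every non-empty Runge open set $\Omega\subset\C^2$ and every $d\geq d_0$, there exist a polynomial $f$ of degree $d$ and an injective holomorphic map $\iota\colon\Omega\to\C^2$ with Jacobian $1$, such that every connected component of $\iota(\Omega)$ is an orbitally bounded wandering Fatou component of the map \eqref{henon}. Distinct components have distinct grand orbits.

Such polynomials $f$ are dense in a non-empty open subset of the space of polynomials of degree $d$, and this open set does not depend on $\Omega$. One can also take $f$ to be transcendental.
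\end{thm}

The set $\Omega$ need not be bounded, and nothing is assumed about its boundary or its topology. The condition on $\delta$ is necessary, since for $|\delta|\geq1$ a comparison of volumes excludes orbitally bounded wandering domains.

\begin{corollary}\label{classification}
For a connected complex surface $X$ the following are equivalent:
\begin{enumerate}
\item $X$ is biholomorphic to a Runge domain in $\C^2$;
\item $X$ is biholomorphic to an orbitally bounded Fatou component of a polynomial H\'enon map;
\item the same holds for a transcendental H\'enon map;
\item the same holds for an entire self-map of $\C^2$.
\end{enumerate}
\end{corollary}

Thus polynomial H\'enon maps of one fixed degree have Fatou components biholomorphic to any convex domain, and to the Short $\C^2$'s constructed by Forn{\ae}ss \cite{Fo}. Forstneri\v c and Wold \cite{FW} showed that $\Sigma\times\C$ has a Runge embedding in $\C^2$ whenever $\Sigma$ is a properly embedded smooth curve in $\C^2$. Hence $\C^*\times\C$ occurs, and so does $\{w^2=\sin z\}\times\C$, whose fundamental group is infinitely generated. Any countable list of Runge domains is realized by a single map (Remark \ref{countable}).

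The wandering orbit passes infinitely often near a tangency between stable and unstable curves of a horseshoe. This mechanism goes back to Colli and Vargas \cite{CV}, and the idea of arranging all the passages by adjusting finitely many parameters in turn is that of Berger and Biebler \cite{BB}. Our main point is to time the passages so that the quadratic term at the tangency balances the contraction of volume. If a passage takes place at time $N$, the balance occurs at the scale $|\delta|^{N/3}$. The rescaled transition maps are then close to quadratic H\'enon maps \emph{with Jacobian one}, and we show that their coefficients can be prescribed almost at will. Long compositions of such maps are as flexible as the automorphisms of Anders\'en--Lempert theory \cite{An,FR}. Compositions of H\'enon-like maps were used in a related way by Turaev \cite{Tu} in smooth conservative dynamics. To locate the boundary of the Fatou component we expel finite sets of points, in the spirit of \cite{BT1}.

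Section \ref{sectionrunge} contains the approximation results. In Section \ref{sectionwandering} we state the proposition on transition maps and deduce Theorem \ref{main} from it. The horseshoe is built in Section \ref{sectiontangencies}, and the proposition is proved in Section \ref{sectionparameter}. The proof does not use the results of \cite{BB}. The degree $d_0$ comes from Runge's theorem and we do not estimate it. The argument needs many parameters, so it does not apply to the quadratic family.

\section{Runge domains and quadratic maps}\label{sectionrunge}

We use the maximum norm on $\C^n$, and write $B(\rho)$ for the open bidisk of radius $\rho$ centered at the origin. The polynomial hull of a compact set $K$ is denoted by $\widehat K$. Recall the Oka--Weil theorem: a function holomorphic near a polynomially convex compact set is a uniform limit of polynomials on that set.

\subsection{The necessary condition}

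\begin{lemma}\label{necessary}
Any union $U$ of orbitally bounded Fatou components of an entire map $F\colon\C^2\to\C^2$ is Runge.
\end{lemma}

\begin{proof}
By Hurwitz's theorem, a limit of iterates on a Fatou component either avoids the line at infinity or takes all its values in it. Hence the iterates are uniformly bounded on compact subsets of $U$. Let $K\subset U$ be compact, and choose $\epsilon>0$ with $K+\overline{B(\epsilon)}\subset U$. The iterates are uniformly bounded on the hull of this set, which contains $\widehat K+B(\epsilon)$. So $\widehat K$ lies in the Fatou set. It follows that $\widehat K\setminus U$ is open and closed in $\widehat K$. It is disjoint from $K$, and is therefore empty by the Oka--Weil theorem.
\end{proof}

Corollary \ref{classification} follows from this lemma and Theorem \ref{main}.

\subsection{Compositions of quadratic maps}

For $a,q\in\C$ let
$$
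S_{a,q}(\xi,\eta):=(a\xi+q\xi^2-\eta,\ \xi).
$$
Let $\mathcal G$ be the set of finite compositions of the linear maps $S_{a,0}$ and the map $S_{0,1}$. The map $S_{0,0}$ is an isometry of order $4$, and $S_{a,0}\circ S_{0,0}^3(\xi,\eta)=(\xi+a\eta,\eta)$. Hence $\mathcal G$ contains $\mathrm{SL}_2(\C)$. It also contains the shear $S_{0,0}^3\circ S_{0,1}(\xi,\eta)=(\xi,\eta-\xi^2)$ and, by linear conjugation, all the shears $(\xi,\eta+s\xi^2)$. In particular $\mathcal G$ is a group.

The next lemma is a version of a standard consequence of Anders\'en--Lempert theory. We include the proof because we need the approximating maps to belong to $\mathcal G$.

\begin{lemma}\label{pushout}
Let $K\subset\C^2$ be a polynomially convex compact set containing $0$. Let $Z\subset\C^2\setminus K$ be finite, let $W\subset\C^2\setminus K$ be open and non-empty, and let $\epsilon>0$. There exists $\Gamma\in\mathcal G$ with $\|\Gamma-\id\|<\epsilon$ on $K$ and $\Gamma(Z)\subset W$.
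\end{lemma}

\begin{proof}
Let $\mathcal P_n$ be the space of homogeneous polynomials of degree $n$, viewed as Hamiltonians for $d\xi\wedge d\eta$. The group $\mathcal G$ contains the flows of the elements of $\mathcal P_2$, and those of the cubes of linear forms, which span $\mathcal P_3$. The Poisson bracket $\{\mathcal P_3,\mathcal P_n\}\subset\mathcal P_{n+1}$ is non-zero, and $\mathcal P_{n+1}$ is an irreducible $\mathcal P_2$-module. So these Hamiltonians generate the Lie algebra $\bigoplus_{n\geq2}\mathcal P_n$.

The flow of a Lie combination of complete vector fields is a uniform limit of compositions of their flows, on any compact set on which it is defined \cite[Section 4.8]{Fbook}. Hence the time-one map of a polynomial Hamiltonian without affine part can be approximated by elements of $\mathcal G$, on any compact set on which it is defined.

Consider ordered configurations $Y=(y_i)$ of $\#Z$ distinct points in $\C^2\setminus K$. They form a connected space, since $\C^2\setminus K$ is connected. Write $Y\to Y'$ if there are elements of $\mathcal G$ arbitrarily close to the identity on $K$ which map each $y_i$ arbitrarily close to $y_i'$. This relation is transitive: choose the second map first, and use its continuity. It is therefore enough to show that each $Y$ has a neighborhood in which $Y'\to Y''$ for all $Y',Y''$.

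The set $K\cup Y$ is polynomially convex. It has a polynomially convex compact neighborhood $E$ contained in a disjoint union of open sets $W_0\supset K$ and $W_i\ni y_i$. Let $y_i',y_i''$ lie in a small ball about $y_i$ inside $E$. Define $h=0$ on $W_0$, and on $W_i$ let $h$ be the linear function with Hamiltonian vector field $y_i''-y_i'$. Approximate $h$ on $E$ by polynomials. Since $h$ vanishes near $0$, we may discard their affine parts. Their time-one maps tend to the identity on $K$, and the images of $y_i'$ tend to $y_i''$. Thus $Y'\to Y''$.
\end{proof}

In the dynamical construction we will be able to choose the coefficient $a$ exactly, but we will only be able to choose $|q|$, and only up to a bounded factor. The value of $q$ will however be known three steps in advance. This is enough to reproduce any element of $\mathcal G$.

\begin{lemma}\label{program}
Let $\Gamma\in\mathcal G$, let $E\subset\C^2$ be compact, and let $M\geq1$ and $\epsilon>0$. There exist numbers $r_1,\dots,r_p\in(0,1]$, bounded functions $a_1,\dots,a_p$ of $(q_1,\dots,q_p)$, with $a_i$ depending only on the $q_l$ with $l\leq i+3$, and constants $\rho,\epsilon'>0$, with the following property. If $r_i\leq|q_i|\leq Mr_i$ and $\|G_i-S_{a_i,q_i}\|\leq\epsilon'$ on $B(\rho)$ for all $i$, then $E$ and all its images $G_i\circ\dots\circ G_1(E)$ lie in $B(\rho)$, and
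$$
\|G_p\circ\dots\circ G_1-\Gamma\|<\epsilon\quad\text{on }E.
$$
\end{lemma}

\begin{proof}
The map $\Lambda_\mu(\xi,\eta)=(\mu\xi,\eta/\mu)$ satisfies
$$
\Lambda_\mu=S_{-\mu,0}\circ S_{-1/\mu,0}\circ S_{-\mu,0},\qquad
\Lambda_\mu\circ S_{0,q}\circ\Lambda_\mu=S_{0,1}\quad\text{if }\mu^3q=1.
$$
Write $\Gamma$ as a composition of maps $S_{a,0}$ and $S_{0,1}$, and replace each $S_{0,1}$ by these seven factors. For the middle factor put $r_i=1$, and choose $\mu$ with $\mu^3q_i=1$ in the other six. (If $|q_i|\notin[1,M]$, put $\mu=1$.) For all admissible values of the middle coefficients the composition equals $\Gamma$, and its factors range over a compact family. For the linear factors take $r_i$ very small. The conclusion follows by uniform continuity.
\end{proof}

We call the finite sequence $(r_i,a_i)$ a \emph{program} for $\Gamma$.

\section{Wandering domains with prescribed complex structure}\label{sectionwandering}

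\begin{defn}
A \emph{control} is a sequence $(r_k,a_k)_{k\geq0}$, where $e^{-k}\leq r_k\leq1$ and $a_k$ is an arbitrary function of $k+4$ complex variables with $|a_k|\leq e^k$. Once a sequence $(q_k)_{k\geq0}$ is given, we also write $a_k$ for the number $a_k(q_0,\dots,q_{k+3})$.
\end{defn}

For $P\in\C^2$ we write $F^n(P)=(z_n(P),z_{n-1}(P))$. If $D$ is a disk, then $\frac34D$ is the concentric disk with $\frac34$ of its radius.

\begin{prop}\label{steering}
Let $0<|\delta|<1$. There exist a non-empty open set $\mathcal N\subset\mathcal O(\C)$, polynomials $g_1,\dots,g_m$, a constant $M\geq1$, and a finite family $\mathcal D$ of pairwise disjoint disks, with the following property. For every $f\in\mathcal N$ and $0<\epsilon<1$ there is an integer $N_0$ such that, for every control, one can find
\begin{itemize}
\item a parameter $t\in\C^m$ with $\|t\|<\epsilon$,
\item integers $N_0<N_1<\cdots$ with $N_{k+1}\leq1.001\,N_k$,
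\item a sequence $(D_n)_{n\geq N_0}$ in $\mathcal D$ which is not eventually periodic,
\item complex numbers $q_k,x_k,\ell_k$ with $r_k\leq|q_k|\leq Mr_k$, $x_k\in D_{N_k}$ and $|\ell_k|\geq|\delta|^{N_k}$,
\end{itemize}
such that the following holds for all $k\geq5$. Here $F$ is the H\'enon map defined by $f_t:=f+\sum t_ig_i$, and $\xi_k(P):=(z_{N_k}(P)-x_k)/\ell_k$.
\begin{itemize}
\item[(i)] There are holomorphic maps $\Theta_k,G_k\colon B(e^k)\to\C^2$, with $\Theta_k$ injective, such that
$$
\|G_k-S_{a_k,q_k}\|\leq e^{-k},\qquad |\delta^{1-N_k}\det d\Theta_k-1|\leq e^{-k},
$$
and $F^{N_{k+1}-N_k}\circ\Theta_k=\Theta_{k+1}\circ G_k$ on $G_k^{-1}(B(e^{k+1}))$.
\item[(ii)] If $F^{N_k}(P)=\Theta_k(\xi,\eta)$, then $(\xi_k(P),\xi_{k-1}(P))=(\xi,\eta)$. For each $n$ with $N_{k-1}\leq n\leq N_k$, the values $z_n(P)$ at all such points $P$ form a subset of $\frac34D_n$ of diameter at most $e^{-k}$.
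\item[(iii)] If $z_n(P)\in D_n$ for $N_{k-1}\leq n\leq N_{k+1}$, then at the point $P$
$$
|\xi_{k+1}|\geq\tfrac12|q_k||\xi_k|^2-(|a_k|+1)|\xi_k|-|\xi_{k-1}|-1.
$$
\end{itemize}
\end{prop}

We postpone the proof, and devote the rest of this section to deducing Theorem \ref{main}. Fix $f\in\mathcal N$, $\epsilon$, and the corresponding $N_0$. After a translation we may assume that $0\in\Omega$. Choose polynomially convex compact sets $K_j$ exhausting $\Omega$, with $0\in K_1$ and $K_j\subset\operatorname{int}K_{j+1}$, and radii $\rho_j$ with $K_j\subset B(\rho_j)$.

We will use the following consequence of the Cauchy estimates and the contraction principle. If $T$ is holomorphic and $\|T-\id\|\leq d/10$ on the $d$-neighborhood of a set, then $T$ has a holomorphic right inverse on the $d/2$-neighborhood of that set, which moves points by at most $d/10$.

\subsection{Pauses}

A \emph{pause} in a control is an interval of indices on which $a_k=0$ and $r_k$ is halved at each step. During a pause
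$$
\|G_k-S_{0,0}\|\leq Mr_k(\rho+1)^2+e^{-k}\quad\text{on }B(\rho+1),
$$
provided $\rho+1\leq e^k$. Recall that $S_{0,0}$ is an isometry of order $4$. Hence a composition of $4n$ consecutive maps in a pause satisfies
\begin{equation}\label{pause}
\|G_{k+4n-1}\circ\dots\circ G_k-\id\|\leq 2Mr_k(\rho+1)^2+2e^{-k}\quad\text{on }B(\rho),
\end{equation}
as long as the right hand side is less than $1$. The intermediate images then stay in $B(\rho+1)$. So a pause hardly affects bounded sets. On the other hand it expels distant points.

\begin{lemma}\label{expel}
Suppose that a pause starts at $k^*\geq5$, and that its length exceeds a constant depending only on $k^*$. If
$$
|\xi_{k^*}(P)|\geq\max\{|\xi_{k^*-1}(P)|,\ 100/r_{k^*}\},
$$
then $z_n(P)\notin D_n$ for some $n\geq N_{k^*-1}$.
\end{lemma}

\begin{proof}
Otherwise (iii) applies for all $k\geq k^*$. Put $s_k:=r_k|\xi_k|$. During the pause, the inequalities $s_k\geq100$ and $|\xi_k|\geq|\xi_{k-1}|$ imply
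$$
|\xi_{k+1}|\geq(s_k/2-3)|\xi_k|\geq s_k|\xi_k|/5,\qquad s_{k+1}\geq s_k^2/10.
$$
So $|\xi_k|$ grows doubly exponentially. If the pause is long enough, we reach an index with $|\xi_k|\geq\max\{|\xi_{k-1}|,e^{3k}\}$. For an arbitrary control this inequality implies
$$
|\xi_{k+1}|\geq\left(\tfrac12e^{-k}|\xi_k|-e^k-3\right)|\xi_k|\geq|\xi_k|^{3/2},
$$
and so it persists. Thus $\log|\xi_k|$ grows at least like $(3/2)^k$. But $z_{N_k}(P)-x_k$ is bounded, so that $\log|\xi_k|=O(N_k)=O(1.001^k)$. This is a contradiction.
\end{proof}

\subsection{Choosing the control}

The control begins with the pause $r_k=2^{-k}$, and continues with stages $j=1,2,\dots$. Stage $j$ consists of a program, occupying the indices $k_j\leq k<k_j^*$, followed by a pause, occupying $k_j^*\leq k<k_{j+1}$. All pauses have length divisible by $4$. With the objects that Proposition \ref{steering} will provide, we write
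$$
\iota_j:=F^{-N_{k_j}}\circ\Theta_{k_j},\qquad T_j:=G_{k_{j+1}-1}\circ\dots\circ G_{k_j}.
$$
Then $\iota_j=\iota_{j+1}\circ T_j$ at every point whose successive images stay in the bidisks $B(e^k)$. The choices below use only the bounds stated in the proposition, so they can be made before it is applied.

Suppose that the control has been defined up to the start of the pause preceding stage $j$.

\smallskip
\emph{Step 1.} Continue this pause for a multiple of $4$ steps, up to a large index $k_j'\geq5$. We require that the pause is already long enough for Lemma \ref{expel}, and that for $k=k_j'$ and $\rho=\rho_j+3$ the bound \eqref{pause} applies and is at most $1/10$. Whatever the later choice of $k_j$, we then have
$$
\iota_j(B(\rho_j+2))\subset F^{-N_{k_j'}}\circ\Theta_{k_j'}(B(\rho_j+3)).
$$
By (ii) the maps $\Theta_k$ take values in a fixed bounded set. Moreover $\|t\|<1$ and $N_{k_j'}\leq2^{k_j'}N_0$. So $\|\iota_j\|$ is bounded on $B(\rho_j+2)$ by a constant $C_j\geq1$ which is already determined. By the Cauchy estimates, $\iota_j$ will be $C_j$-Lipschitz on $B(\rho_j+1)$.

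\smallskip
\emph{Step 2.} Choose a finite set $Z_j\subset B(\rho_j+1)\setminus K_j$ such that every point of $\partial K_j$ is within $1/(jC_j)$ of $Z_j$. Choose a polynomially convex compact set $K_j'\subset B(\rho_j+1)\setminus Z_j$ which contains the $d_j$-neighborhood of $K_j$, where $0<d_j\leq1/(jC_j)$, and $d_j\leq d_{j-1}/2$ if $j>1$. Then choose $\tau_j\in(0,1)$ with
$$
2M\tau_j(\rho_j+3)^2<d_j/40.
$$

\smallskip
\emph{Step 3.} By Lemma \ref{pushout} there is $\Gamma_j\in\mathcal G$ with $\|\Gamma_j-\id\|<d_j/20$ on $K_j'$ and
\begin{equation}\label{far}
\Gamma_j(Z_j)\subset\{|\xi|>\max(|\eta|,100/\tau_j)\}.
\end{equation}
By Lemma \ref{program} choose a program for $\Gamma_j$ on $K_j'\cup Z_j$, so accurate that the resulting composition also has these two properties.

\smallskip
\emph{Step 4.} Insert this program at a large index $k_j\equiv k_j'\pmod4$, and start the next pause with $r_{k_j^*}=\tau_j$. For $k_j$ large the bounds required of a control hold, and the constants of Lemma \ref{program} satisfy $\rho\leq e^{k_j}$ and $\epsilon'\geq e^{-k_j}$. Also, the bound \eqref{pause} for $k=k_j^*$ and $\rho=\rho_j+2$ is then less than $d_j/20$. Hence
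\begin{equation}\label{close}
\|T_j-\id\|\leq d_j/10\quad\text{on }K_j',
\end{equation}
and the images of $K_j'$ stay in the bidisks $B(e^k)$ throughout stage $j$.

\smallskip
This defines a control, to which we now apply Proposition \ref{steering}.

\subsection{The Fatou components}

\begin{lemma}\label{embedding}
A subsequence of $(\iota_j)$ converges on $\Omega$ to an injective holomorphic map $\iota$ with Jacobian $1/\delta$. For every $j$ we have $\iota(K_j)\subset\iota_j(K_j')$, and $\|\iota-\iota_j\|\leq1/j$ on $K_j$.
\end{lemma}

\begin{proof}
By \eqref{close}, each $T_i$ has a right inverse $T_i^{-1}$ on the $d_i/2$-neighborhood of $K_i$, which moves points by at most $d_i/10$. Since $d_{i+1}\leq d_i/2$, for $J>j$ the map $T_j^{-1}\circ\dots\circ T_{J-1}^{-1}$ is defined on $K_j$ and moves points by at most $d_j/5$. On $K_j$ we have
$$
\iota_J=\iota_j\circ T_j^{-1}\circ\dots\circ T_{J-1}^{-1}.
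$$
Hence $\iota_J(K_j)\subset\iota_j(K_j')$, and $\|\iota_J-\iota_j\|\leq C_jd_j\leq1/j$ on $K_j$. Montel's theorem gives a limit $\iota$ with the same properties. Its Jacobian is $1/\delta$ by (i). A limit of injective holomorphic maps is injective if its Jacobian has no zeros.
\end{proof}

\begin{lemma}\label{components}
Every component of $\iota(\Omega)$ is an orbitally bounded wandering Fatou component of $F$, and distinct components have distinct grand orbits.
\end{lemma}

\begin{proof}
For $J\geq j$ we have $\iota(K_j)\subset\iota_J(K_J')$. Hence $F^{N_k}(\iota(K_j))\subset\Theta_k(B(e^k))$ for all $k\geq k_j$. By (ii), the sets $F^n(\iota(K_j))$ are uniformly bounded, their diameters tend to zero, and
\begin{equation}\label{follow}
z_n(\iota(K_j))\subset\tfrac34D_n\quad\text{for all large }n.
\end{equation}
In particular $\iota(\Omega)$ lies in the Fatou set.

Let $U$ be a Fatou component which meets $\iota(\Omega)$. By the identity principle all limits of the iterates on $U$ are finite constants. So $\operatorname{diam}F^n(E)\to0$ for every compact $E\subset U$. Suppose that $U$ contains a point $P\in\partial\iota(\Omega)$, and let $E\subset U$ be a closed ball centered at $P$. Since $\mathcal D$ is finite, \eqref{follow} gives an integer $n_0$ with
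\begin{equation}\label{followball}
z_n(E)\subset D_n\quad\text{for all }n\geq n_0.
\end{equation}
Any ball about $P$ meets $\iota(K_j)$ for large $j$, and is not contained in it. So the distance from $P$ to $\iota(\partial K_j)$ tends to zero. By Lemma \ref{embedding} and the choice of $Z_j$, every point of $\iota(\partial K_j)$ is within $2/j$ of $\iota_j(Z_j)$. Hence $E$ contains a point of $\iota_j(Z_j)$ for all large $j$. By \eqref{far} and (ii) this point satisfies the hypothesis of Lemma \ref{expel} with $k^*=k_j^*$. For large $j$ this contradicts \eqref{followball}. Therefore $U$ is a component of $\iota(\Omega)$.

Finally suppose that $F^p(U)=U'$, where $p\geq1$ and $U,U'$ are components of $\iota(\Omega)$, possibly equal. By \eqref{follow} the disks $D_{n+p}$ and $D_n$ intersect, and hence coincide, for all large $n$. This is impossible, since $(D_n)$ is not eventually periodic.
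\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Polynomials are dense in $\mathcal O(\C)$, so there is $d_0>\max\deg g_i$ such that $\mathcal N$ contains polynomials of every degree $d\geq d_0$. It also contains transcendental functions. For each such $f$ we have found an arbitrarily small $t$ for which Lemma \ref{components} holds. The function $f_t$ has the same degree as $f$, or is transcendental if $f$ is. To obtain Jacobian $1$, apply the construction to the image of $\Omega$ under a linear map with determinant $\delta$.
\end{proof}

\begin{remark}\label{countable}
Any sequence of Runge domains $\Omega_1,\Omega_2,\dots$ is realized by a single H\'enon map. Indeed, take an automorphism with infinitely many attracting fixed points, such as the map $G$ in \cite[Section 6]{ABFP}. Their basins $A_i$ are biholomorphic to $\C^2$, so we can regard $\Omega_i$ as a subset of $A_i$. If $K\subset\bigcup\Omega_i$ is compact, then $\widehat K\subset\bigcup A_i$ by Lemma \ref{necessary}. By the Oka--Weil theorem $\widehat K\cap A_i$ lies in the $\mathcal O(A_i)$-hull of $K\cap A_i$, hence in $\Omega_i$. So $\bigcup\Omega_i$ is Runge, and Theorem \ref{main} applies to it.
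\end{remark}

\section{Persistent tangencies}\label{sectiontangencies}

Orbits of the map \eqref{henon} correspond to solutions of the recurrence
\begin{equation}\label{recurrence}
z_{n+1}+\delta z_{n-1}=f(z_n).
\end{equation}
We choose $f$ to be nearly affine and very steep on many small disks, and nearly quadratic on a few others.

\subsection{The model}

Let $\sigma$ be a large constant, depending only on $\delta$, and put
$$
\theta:=\log\frac1{|\delta|},\qquad m:=\left\lceil\frac{30\log\sigma}{\theta}\right\rceil,\qquad R:=4m+2,\qquad\Delta:=D(0,R).
$$
All statements in this section hold for $\sigma$ sufficiently large. We assume in particular that $\log\sigma\geq1000\,\theta$. Note that $R$ grows only logarithmically with $\sigma$.

We fix a finite alphabet. Each letter $b$ has a center $c_b$, a slope $\sigma_b$, and a disk $\Delta_b:=D(c_b,4R/\sigma_b)$. One letter, called $o$, has center $2$ and slope $\sigma$. The others have centers in $\D$ and slope $\sigma^2$ or $\sigma^{5/2}$. For each of these two slopes, we require that every point of $\D$ is within $\sigma^{-7/4}$ of the center of a letter with that slope. Since $R/\sigma^2$ is much smaller than $\sigma^{-7/4}$, this can be done so that the disks $\Delta_b$ have disjoint closures.

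For $1\leq i\leq m$ let $u_i:=4i$ and $U_i:=D(u_i,1/2)$. The family $\mathcal D$ consists of the disks $\Delta_b$ and $U_i$, all of which lie in $\Delta$. Define
$$
f^*(z):=\begin{cases}\sigma_b(z-c_b)&\text{near }\overline\Delta_b,\\ (z-u_i)^2+2\delta&\text{near }\overline D(u_i,1).\end{cases}
$$
Let $\mathcal N$ be the set of entire functions $f$ for which $f-f^*$ and its first two derivatives are less than $1/(2\sigma)$ in modulus on these closed disks. Let $g_i$ be a polynomial which, in the same sense, is within $1/(2m\sigma)$ of the characteristic function of $\overline D(u_i,1)$. By Runge's theorem $\mathcal N$ is non-empty and the $g_i$ exist.

From now on we fix $f\in\mathcal N$, and consider the recurrence \eqref{recurrence} for $f_t$, with $t\in\D^m$. The dependence on $t$ is often omitted.

\subsection{Passages through the horseshoe}

Let $\ww=b_1\cdots b_n$ be a word, and let $x,y\in\Delta$. We look for a solution of \eqref{recurrence} at the times $1,\dots,n$, with $z_0=x$, $z_{n+1}=y$ and $z_j\in\Delta_{b_j}$. The equations read
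$$
z_j=c_{b_j}+\sigma_{b_j}^{-1}\big(z_{j+1}+\delta z_{j-1}-(f_t-f^*)(z_j)\big).
$$
The right hand side is a contraction of $\prod\Delta_{b_j}$ into $\prod\frac34\Delta_{b_j}$. So there is a unique solution, and it is holomorphic in $(x,y,t)$. We put
$$
A_\ww(x,y):=z_1,\qquad B_\ww(x,y):=z_n,\qquad\alpha_\ww:=\partial_yA_\ww,\qquad[\ww]:=|\alpha_\ww(0,0)|.
$$
For the empty word, $A=y$, $B=x$ and $\alpha=1$.

\begin{lemma}\label{words}
For a word $\ww$ of length $n$ the following hold.
\begin{enumerate}
\item $\partial_xB_\ww=\delta^n\alpha_\ww$, and both $\sum_{j=1}^n|\partial_xz_j|$ and $\sum_{j=1}^n|\partial_yz_j|$ are at most $2/\sigma$.
\item The derivatives of $\log\alpha_\ww$ in $x$ and $y$ are at most $4/\sigma^3$. In particular, for fixed $t$, the ratio of any two values of $\alpha_\ww$ is within $1/\sigma$ of $1$.
\item $(2\sigma^{5/2})^{-n}\leq[\ww]\leq(2/\sigma)^n$, and $\log\alpha_\ww$ is $n$-Lipschitz in $t$ for $\|t\|\leq1/2$.
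\item $1/2\leq\sigma_b[b]\leq2$ for a letter $b$, and $1/2\leq[\ww\ww']/([\ww][\ww'])\leq2$ for any word $\ww'$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $n\geq1$. Let $T$ be the tridiagonal matrix with entries $f_t'(z_j)$ on the diagonal, $-1$ above it and $-\delta$ below it. Differentiating \eqref{recurrence} gives $T\,dz=\delta\mathbf e_1\,dx+\mathbf e_n\,dy$. By Cramer's rule $\alpha_\ww=1/\det T$ and $\partial_xB_\ww=\delta^n/\det T$. By diagonal dominance $T^{-1}$ has norm at most $2/\sigma$ on $\ell^1$. This proves (1).

Statement (2) follows from $|f_t''(z_j)|\leq1/\sigma$ and the formula
$$
d\log\det T=\sum_j(T^{-1})_{jj}f_t''(z_j)\,dz_j.
$$

Next, $\det T=\prod\pi_j$, where $\pi_1=f_t'(z_1)$ and $\pi_j=f_t'(z_j)-\delta/\pi_{j-1}$. By induction $|\pi_j-\sigma_{b_j}|\leq1$. So a branch of $\log(\alpha_\ww\prod\sigma_{b_j})$ is bounded by $2n/\sigma$. With the Cauchy estimates in $t$, this gives (3) and the first part of (4).

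Finally, let $T_1,T_2$ be the diagonal blocks of the matrix of $\ww\ww'$. Its determinant is
$$
\det T_1\,\det T_2\,\big(1-\delta(T_1^{-1})_{nn}(T_2^{-1})_{11}\big).
$$
Since $1/\det T_1$ and $1/\det T_2$ are values of $\alpha_\ww$ and $\alpha_{\ww'}$, the rest of (4) follows from (2).
\end{proof}

\subsection{Folds}

A holomorphic function $\varphi$ on $D(u_i,1)$ will be called a \emph{fold} if $\varphi(x)-(x-u_i)^2$ is within $10R/\sigma$ of a constant. Then $\varphi''=2+O(R/\sigma)$ on $U_i$, and $\varphi$ has a unique critical point in $U_i$. This point is within $O(R/\sigma)$ of $u_i$, and the critical value is within $O(R/\sigma)$ of the constant. The implied constants here are absolute.

The folds on a given disk form a convex set. Differentiating along a segment shows that two folds with $|\varphi-\tilde\varphi|\leq\epsilon$ have critical values at distance at most $\epsilon$, and critical points at distance at most $2\epsilon$.

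For words $\ww^-,\ww^+$ and $x^\pm\in\Delta$, the function
\begin{equation}\label{fold}
x\longmapsto\Phi_{\ww^-,\ww^+}(x^-,x,x^+):=f_t(x)-A_{\ww^+}(x,x^+)-\delta B_{\ww^-}(x^-,x)
\end{equation}
is a fold on each $D(u_i,1)$. It vanishes exactly when the passage from $x^-$ to $x$ along $\ww^-$ and the passage from $x$ to $x^+$ along $\ww^+$ join to a solution of \eqref{recurrence}. A zero critical value thus corresponds to a tangency.

By Lemma \ref{words}, the derivatives of \eqref{fold} with respect to $x^+$ and $x^-$ are constant up to a relative error $1/\sigma$. The moduli of these constants are the \emph{weights}
$$
p^+:=[\ww^+],\qquad p^-:=|\delta|^{n+1}[\ww^-],
$$
where $n$ is the length of $\ww^-$.

The following lemma says that tangencies persist for all small parameters. Persistent tangencies in $\C^2$ were first constructed by Buzzard \cite{Bu}. The short argument below resembles the recurrent compact set criterion of Moreira and Yoccoz \cite{MY}.

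\begin{lemma}\label{tangency}
Let $\|t\|\leq1/4$, $1\leq i\leq m$ and $0<\epsilon<1$. There are words $\vv^-,\vv^+$ with weights $p^\pm\in[\sigma^{-3}\epsilon,\epsilon]$ such that the fold $\Phi_{\vv^-,\vv^+}(0,\cdot,0)$ on $D(u_i,1)$ has critical value $V$ with $|V|\leq\epsilon$.
\end{lemma}

\begin{proof}
We add letters one at a time. Let $p$ denote the larger weight and $\sigma^{-g}p$ the smaller one. We maintain the conditions
\begin{equation}\label{invariant}
|V|\leq p/2,\qquad 3/4\leq g\leq3/2.
\end{equation}
They hold for $\vv^-=o$ and $\vv^+$ empty, since then $p=p^+=1$, the exponent $g$ is close to $1$, and $V=t_i+O(R/\sigma)$.

Assume \eqref{invariant}, and suppose first that $p=p^+$. Let $V(y)$ be the critical value of $\Phi_{\vv^-,\vv^+}(0,\cdot,y)$. Its derivative is a value of $-\alpha_{\vv^+}$, so by Rouch\'e's theorem $V(y)$ has a zero in $\D$. Put $s=2$ if $g\leq9/8$, and $s=5/2$ otherwise. Choose a letter $b$ with slope $\sigma^s$ whose center is within $\sigma^{-7/4}$ of this zero, and replace $\vv^+$ by $\vv^+b$.

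For each $x$ we have $A_{\vv^+b}(x,0)=A_{\vv^+}(x,z)$ for some $z\in\Delta_b$. Hence the new fold is within $8Rp/\sigma^2$ of $\Phi_{\vv^-,\vv^+}(0,\cdot,c_b)$. The modulus of its critical value is at most
$$
2p\sigma^{-7/4}+8Rp\sigma^{-2}\leq\tfrac12\sigma^{-3/2}p\leq\tfrac12p^-.
$$
The weight $p^+$ has been multiplied by $\sigma^{-s}$, up to a factor bounded independently of $\sigma$. So $p^-$ is now the larger weight, and the new exponent is within $1/8$ of $s-g\in[7/8,11/8]$. Thus \eqref{invariant} holds again.

If $p=p^-$ we argue in the same way with the variable $x^-$, and replace $\vv^-$ by $b\vv^-$. We stop as soon as $p\leq\epsilon$. At that moment $p\geq\sigma^{-3/2}\epsilon$, so both weights are at least $\sigma^{-3}\epsilon$.
\end{proof}

\section{Selecting the parameter}\label{sectionparameter}

We now prove Proposition \ref{steering}, with $M:=\sigma^4$. Fix a control. The orbit will visit $U_{i(k)}$ at time $N_k$, where $i(k)\equiv k\pmod m$. Between the times $N_k$ and $N_{k+1}$ it will follow a word $\ww_k$ of length $n_k$, so that
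$$
N_{k+1}=N_k+n_k+1.
$$
This determines the sequence $(D_n)$. We put $L_k:=\theta N_k$, so that $|\delta|^{N_k}=e^{-L_k}$.

From here on, the constants $C$ and those implicit in $O(k+1)$ may depend on $\delta$ and $\sigma$, but not on $k$, $N_0$ or the control. The integer $N_0$ is chosen large compared to all of them.

\subsection{The induction}

We construct the words together with parameters $t^0=0,t^1,t^2,\dots$, in such a way that
\begin{equation}\label{growth}
\Big(1+\frac{\theta}{8\log\sigma}\Big)L_k\leq L_{k+1}\leq1.001\,L_k,\qquad\|t^{k+1}-t^k\|\leq e^{-L_k/12}.
\end{equation}
These bounds have three consequences, which we use at each step for the indices already treated. First, any term $O(k+1)$ is an arbitrarily small fraction of $L_k$. Second, all the $t^k$ are small, and $\|t^{k'}-t^k\|\leq2e^{-L_k/12}$ for $k'>k$. Third, by Lemma \ref{words}(3), for a word of length at most $L_k$ the values of $[\ww]$ at $t^k$ and at any later parameter differ by a factor at most $2$.

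To each index $j\geq0$ we will attach a pair of words $\vv_j^-,\vv_j^+$ given by Lemma \ref{tangency}. We write
$$
\varphi_j:=\Phi_{\vv_j^-,\vv_j^+}(0,\cdot,0)\quad\text{on }D(u_{i(j)},1),
$$
and denote the critical point and critical value of this fold by $y_j(t)$ and $V_j(t)$. We let $h_j$ be the number $\frac12\varphi_j''(y_j)$, evaluated at the parameter for which the pair was chosen. It is close to $1$.

To start, choose $\vv_0^\pm$ for the parameter $t^0$ and $\epsilon_0:=e^{-L_0/10}$. Put $q_0:=r_0$, and choose $\ell_0$ with $q_0=h_0\ell_0^3\delta^{-N_0}$. Step $k\geq0$ has two parts: the choice of $\ww_k$ and the choice of $t^{k+1}$.

\subsection{Timing the next passage}

Choose $\vv_{k+1}^\pm$ by Lemma \ref{tangency}, for the parameter $t^k$, the index $i(k+1)$, and $\epsilon_{k+1}:=e^{-L_k/10}$. Both words have length at most $L_k$. For an integer $\nu\geq0$ let
$$
\ww_k:=\vv_k^+\,o^\nu\,\vv_{k+1}^-,
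$$
and let $\hat\alpha_k$ be the number $\alpha_{\ww_k}(y_k,y_{k+1})$, evaluated at $t^k$. Define $\ell_{k+1}$ and $q_{k+1}$ by
\begin{equation}\label{scales}
\hat\alpha_k\ell_k\ell_{k+1}=\delta^{N_k},\qquad q_{k+1}=h_{k+1}\ell_{k+1}^3\delta^{-N_{k+1}}.
\end{equation}
Then
\begin{equation}\label{product}
q_kq_{k+1}=h_kh_{k+1}\,\delta^{N_k-n_k-1}\,\hat\alpha_k^{-3}.
\end{equation}

For $\nu=0$ we have $[\ww_k]\geq\epsilon_k\epsilon_{k+1}/C\geq e^{-L_k/5}/C$. Since $|\delta|^{n_k}\geq[\ww_k]$, the modulus of \eqref{product} is then at most $Ce^{-L_k/5}$, and so $|q_{k+1}|<r_{k+1}$. By Lemma \ref{words}(4), increasing $\nu$ by one multiplies $|q_{k+1}|$ by a factor between $2$ and $\sigma^4$. We fix the least $\nu$ for which $|q_{k+1}|\geq r_{k+1}$. Then $|q_{k+1}|\leq Mr_{k+1}$.

Taking logarithms in \eqref{product} gives
$$
3\log(1/[\ww_k])+\theta n_k=L_k+O(k+1).
$$
By Lemma \ref{words}(3) it follows that $L_k/(8\log\sigma)\leq n_k\leq L_k/(2\log\sigma)$. This proves the first part of \eqref{growth}. It also gives, at $t^k$ and at all later parameters,
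\begin{equation}\label{sizes}
[\ww_k]\leq e^{-0.33L_k},\qquad|\ell_k|=e^{-L_k/3+O(k+1)}.
\end{equation}

\subsection{Adjusting the parameter}

For $j\geq1$ let $\Phi_j:=\Phi_{\ww_{j-1},\ww_j}$, with middle variable in $D(u_{i(j)},1)$. The word $\ww_{j-1}$ ends with $\vv_j^-$, and $\ww_j$ begins with $\vv_j^+$. So each value $\Phi_j(x^-,x,x^+)$ equals $\Phi_{\vv_j^-,\vv_j^+}(z^-,x,z^+)$ for some $z^\pm\in\Delta$. Therefore, at $t^{j-1}$ and at all later parameters,
\begin{equation}\label{short}
|\Phi_j(x^-,\cdot,x^+)-\varphi_j|\leq C\epsilon_j\quad\text{for all }x^\pm\in\Delta.
\end{equation}

Let $x_j'$ be the critical point of $\Phi_j(0,\cdot,0)$, and let $x_j''$ be the critical point of $\Phi_j(x_{j-1}',\cdot,x_{j+1}')$. For $j\geq3$ put
$$
E_j(t):=\Phi_j(x_{j-1}'',x_j'',x_{j+1}''),\qquad\zeta_j:=\frac{a_j}{2q_j},\qquad\gamma_j:=\zeta_{j+1}+\zeta_{j-1}-q_j\zeta_j^2,
$$
where the formula for $\zeta_j$ is also used for $j=2$. The function $E_j$ is holomorphic on $\D^m$, and is determined by the words up to $\ww_{j+2}$. The number $\gamma_j$ is determined by $q_0,\dots,q_{j+4}$. Both $\zeta_j$ and $\gamma_j$ are bounded by $e^{C(j+1)}$.

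We require $t^k$ to solve the following system $(\Sigma_k)$ of $m$ equations, one for each $j$ with $k-m<j\leq k$:
$$
\begin{cases}
t_{i(j)}=0&\text{if }j\leq0,\\
E_j(t)=\gamma_j\delta^{N_j}/\ell_j&\text{if }3\leq j\leq k-4,\\
V_j(t)=0&\text{otherwise.}
\end{cases}
$$
Clearly $t^0$ solves $(\Sigma_0)$. Once $\ww_k$ and $q_{k+1}$ have been chosen, the system $(\Sigma_{k+1})$ is defined. At most two of its equations do not belong to $(\Sigma_k)$.

The first is $V_{k+1}=0$, which $t^k$ satisfies up to an error $\epsilon_{k+1}$. The second, present when $k\geq6$, is the equation for $E_j$ with $j=k-3$. By \eqref{short} we have $|x_j''-y_j|\leq C\epsilon_j$ and $|E_j-V_j|\leq C\epsilon_j$ at $t^k$. Moreover $V_j(t^k)=0$, and $|\gamma_j\delta^{N_j}/\ell_j|\leq\epsilon_j$ by \eqref{sizes}. So this equation holds at $t^k$ up to an error $C\epsilon_{k-3}$. Altogether, $t^k$ solves $(\Sigma_{k+1})$ up to an error $Ce^{-L_k/11}$.

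On $\D^m$, the left hand side of the equation with index $j$ differs from $t_{i(j)}$ by a constant plus a function bounded by an absolute multiple of $R/\sigma$. Each coordinate of $t$ occurs for exactly one $j$. By the Cauchy estimates, on $\{\|t\|\leq1/2\}$ the left hand sides therefore form a map which differs from the identity by a $\frac12$-Lipschitz map. The contraction principle gives a solution $t^{k+1}$ of $(\Sigma_{k+1})$ with
$$
\|t^{k+1}-t^k\|\leq2Ce^{-L_k/11}\leq e^{-L_k/12}.
$$
This completes the induction.

\subsection{Rescaling}

Let $t:=\lim t^k$. For $N_0$ large we have $\|t\|<\epsilon$. From now on all functions are evaluated at $t$, and $k\geq5$. We call a quantity \emph{negligible} if it is bounded by $e^{C(k+1)-L_k/20}$. This property is preserved under multiplication by $e^{C(k+1)}$. For $N_0$ large, the finitely many negligible quantities that appear below are smaller than $e^{-k}/100$.

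The equation for $E_k$ belongs to $(\Sigma_{k+m-1})$, and $L_{k+m-1}\geq12L_k$ by \eqref{growth} and the choice of $m$. Hence
\begin{equation}\label{tuned}
|E_k(t)-\gamma_k\delta^{N_k}/\ell_k|\leq2\|t-t^{k+m-1}\|\leq4e^{-L_k}.
\end{equation}
This is the only place where the number of parameters matters. Define
$$
x_k:=x_k''+\ell_k\zeta_k\in\tfrac34U_{i(k)},
$$
define $x_4$ by the same formula, and put $x_j:=u_{i(j)}$ for $j<4$. Let
$$
\Psi_k(\eta,\xi,\xi^+):=\frac{\ell_k}{\delta^{N_k}}\,\Phi_k(x_{k-1}+\ell_{k-1}\eta,\ x_k+\ell_k\xi,\ x_{k+1}+\ell_{k+1}\xi^+).
$$
By Lemma \ref{words}(1) and \eqref{scales},
\begin{equation}\label{derivatives}
\partial_{\xi^+}\Psi_k=-\frac{\alpha_{\ww_k}}{\hat\alpha_k},\qquad
\partial_\eta\Psi_k=-\frac{\alpha_{\ww_{k-1}}}{\hat\alpha_{k-1}},\qquad
\partial_\xi^2\Psi_k=2q_k\,\frac{\partial_x^2\Phi_k}{2h_k}.
\end{equation}

\begin{lemma}\label{rescaled}
On the polydisk of radius $Me^{3k}$ about the origin, the difference
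$$
\Psi_k(\eta,\xi,\xi^+)-(a_k\xi+q_k\xi^2-\eta-\xi^+)
$$
is negligible.
\end{lemma}

\begin{proof}
By \eqref{sizes} and \eqref{short}, on this polydisk the three arguments of $\Phi_k$ are at negligible distance from $y_{k-1},y_k,y_{k+1}$. The quantities $L_k\|t-t^{k-1}\|$ and $L_k\|t-t^k\|$ are negligible too. By Lemma \ref{words}(2) and (3), by \eqref{short}, and by the Cauchy estimates, the three quotients in \eqref{derivatives} therefore differ from $1$ by negligible amounts.

The polydisk contains the point $Q:=-(\zeta_{k-1},\zeta_k,\zeta_{k+1})$, which corresponds to $(x_{k-1}'',x_k'',x_{k+1}'')$. By \eqref{tuned} and \eqref{sizes}, $\Psi_k(Q)-\gamma_k$ is negligible.

We next estimate $\partial_\xi\Psi_k(Q)$. By \eqref{sizes} we have $[\ww_j]\leq e^{-0.3L_k}$ for $j\geq k-2$. Hence $|x_{k\pm1}''-x_{k\pm1}'|\leq Ce^{-0.3L_k}$, and so
$$
|\Phi_k(x_{k-1}'',\cdot,x_{k+1}'')-\Phi_k(x_{k-1}',\cdot,x_{k+1}')|\leq Ce^{-0.6L_k}.
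$$
Since $x_k''$ is the critical point of the second fold, the derivative of the first at $x_k''$ is at most $Ce^{-0.6L_k}$. Multiplying by $|\ell_k^2\delta^{-N_k}|=e^{L_k/3+O(k+1)}$ shows that $\partial_\xi\Psi_k(Q)$ is negligible.

Integrating from $Q$, first in $\xi$ and then in the other two variables, we find that up to a negligible error $\Psi_k$ equals
$$
\gamma_k+q_k(\xi+\zeta_k)^2-(\eta+\zeta_{k-1})-(\xi^++\zeta_{k+1})=a_k\xi+q_k\xi^2-\eta-\xi^+.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{steering}]
The bounds on $N_k$, $q_k$ and $\ell_k$ were obtained above. The sequence $(D_n)$ is not eventually periodic, since the disks $U_i$ occur exactly at the times $N_k$, and $n_k\to\infty$. On $B(e^k)$ define
$$
\Theta_k(\xi,\eta):=\big(x_k+\ell_k\xi,\ B_{\ww_{k-1}}(x_{k-1}+\ell_{k-1}\eta,\ x_k+\ell_k\xi)\big).
$$
This map is injective, because $\partial_xB_{\ww_{k-1}}$ is constant up to a relative error $1/\sigma$. By \eqref{scales} its Jacobian is $\delta^{N_k-1}\alpha_{\ww_{k-1}}/\hat\alpha_{k-1}$, and we have seen that the last quotient is $1$ up to a negligible error.

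If $F^{N_k}(P)=\Theta_k(\xi,\eta)$, then between the times $N_{k-1}$ and $N_k$ the orbit of $P$ is the passage along $\ww_{k-1}$ from $x_{k-1}+\ell_{k-1}\eta$ to $x_k+\ell_k\xi$. Property (ii) now follows from Lemma \ref{words}(1) and \eqref{sizes}.

Let $(\xi,\eta)\in B(e^k)$. By Lemma \ref{rescaled} and Rouch\'e's theorem, the equation $\Psi_k(\eta,\xi,\xi^+)=0$ has a unique solution $\xi^+$ within $e^{-k}$ of $a_k\xi+q_k\xi^2-\eta$. Put $G_k(\xi,\eta):=(\xi^+,\xi)$. The equation says that the passages along $\ww_{k-1}$ and $\ww_k$ join to an orbit. This gives (i).

Finally, let $P$ be as in (iii). By uniqueness of the passages we have $\Psi_k(\xi_{k-1},\xi_k,\xi_{k+1})=0$. Whenever the arguments of $\Phi_k$ lie in $\Delta\times U_{i(k)}\times\Delta$, the three quotients in \eqref{derivatives} are within $1/100$ of $1$. By Lemma \ref{rescaled}, both $\Psi_k(0)$ and $\partial_\xi\Psi_k(0)-a_k$ are negligible. Hence
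$$
0.99|q_k||\xi_k|^2-(|a_k|+1)|\xi_k|-1\leq|\Psi_k(0,\xi_k,0)|\leq1.01\,(|\xi_{k-1}|+|\xi_{k+1}|),
$$
which implies (iii).
\end{proof}

\end{document}
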